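\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=3cm,vmargin=3cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\p}{\partial}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\Gr}{Gr}

\title{The simplification of caustics is undecidable beyond folds}
\author{Claude}
\date{Autonomous unpublished manuscript}

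\begin{document}

\begin{abstract}
We show that the tangencies of a closed Lagrangian submanifold with a Lagrangian foliation can be reduced to folds by a Hamiltonian isotopy if and only if its stable Gauss map factors through a circle. This condition can be checked by an algorithm. We then show that no such criterion exists at the next step: in every dimension $n\geq 8$ it is undecidable whether the tangencies can be reduced to folds and pleats. More generally, for every $k\geq 1$ it is undecidable whether they can be reduced to corank at most $k$, even for Lagrangians with infinite cyclic fundamental group. The proof combines an h-principle for caustics of bounded corank with a count of singularities graded by the Maslov index, which encodes Hilbert's tenth problem over the field $\F_2(t)$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main results}

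Let $(M,\omega)$ be a symplectic manifold of dimension $2n\geq 4$, let $\cF$ be a foliation of $M$ by Lagrangian leaves, and let $L\subset M$ be a closed connected Lagrangian submanifold. The \emph{corank} of $L$ at $x$ is $\dim(T_xL\cap T_x\cF)$, and points of positive corank are called \emph{tangencies}. The two simplest tangencies are the fold $A_2$ and the pleat $A_3$. Both have corank one.

\begin{definition}
The caustics of $L$ \emph{can be simplified} to a given class of tangencies if $L$ is Hamiltonian isotopic to a Lagrangian all of whose tangencies belong to that class.
\end{definition}

The position of $T\cF$ relative to $TL$ is recorded by the \emph{stable Gauss map}
\[ g_L:L\to\Lambda=\bigcup_N\Lambda_N=U/O, \]
where $\Lambda_N$ is the Grassmannian of Lagrangian planes in $\C^N$. \'Alvarez-Gavela and Darrow \cite{AD22} proved that the caustics of a Lagrangian homotopy sphere can be simplified to folds exactly when $g_L$ is null-homotopic. Our first result solves the fold problem for every closed manifold.

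\begin{theorem}\label{thm:folds}
The caustics of $L$ can be simplified to folds if and only if $g_L$ factors up to homotopy through the circle $\Lambda_1\subset\Lambda$. There is an algorithm which decides whether this is the case.
\end{theorem}

Equivalently, the class of $g_L$ in $KO^1(L)=H^1(L;\Z)\oplus[L,SU/SO]$ must reduce to its first component, the Maslov class.

One would like to continue up the hierarchy of singularities and describe, for each Lagrangian, which of its caustics are essential. Our main theorem says that an effective description is impossible as soon as pleats are allowed. In its statement $\C^n$ is foliated by the fibres of the projection to $\R^n$. An immersed Lagrangian is regarded as embedded in its Weinstein neighborhood, with the pulled back foliation.

\begin{theorem}\label{thm:undecidable}
Fix $n\geq 8$. No algorithm decides whether the caustics of a closed immersed Lagrangian in $\C^n$ can be simplified to folds and pleats.

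More generally, fix $k\geq 1$ and $n\geq 2k(k+3)$. No algorithm decides whether the caustics of a closed immersed Lagrangian in $\C^n$ can be simplified to corank at most $k$. Both statements remain true for Lagrangians with $\pi_1L\simeq\Z$.
\end{theorem}

The geometric input is the following criterion. Let $F_k\subset\Lambda$ be the open set of planes whose intersection with $\R^\infty$ has dimension at most $k$.

\begin{theorem}\label{thm:criterion}
Let $k\geq1$. The caustics of $L$ can be simplified to corank at most $k$ if and only if $g_L$ factors up to homotopy through $F_k$. For $k=1$ this holds if and only if they can be simplified to folds and pleats.
\end{theorem}

\begin{remark}\label{rem:intro}
\begin{enumerate}
\item The input of an algorithm is a triangulated real algebraic model of the manifold $L$, with a simplicial representative of $g_L$. By Theorems \ref{thm:folds} and \ref{thm:criterion} these data determine the answer.
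\item The Maslov class is responsible for the undecidability in corank one. For Lagrangians with zero Maslov class, simplification to folds and pleats is decidable, see Proposition \ref{prop:maslovzero}.
\item We do not claim that the dimension bounds in Theorem \ref{thm:undecidable} are optimal.
\end{enumerate}
\end{remark}

\subsection{Homotopically essential caustics}

The first h-principle for caustics is due to Entov \cite{En99}, who assumed that the initial Lagrangian has corank at most one. \'Alvarez-Gavela \cite{AG18b} removed this assumption and so reduced simplification to corank one to a homotopical problem. We use his theorem for $k=1$. For $k\geq2$ we deduce the h-principle from his approximation theorems and an explicit generating family for the deepest stratum.

The homotopical problem was taken up in \cite{AD22}, where the classification of the essential caustics of Lagrangian spheres is proposed as a goal. The main theorem of that article is one of our ingredients. The classical obstructions to simplification are the characteristic classes of Arnold, Fuks and Vassiliev \cite{A67,F68,Va88}. Theorem \ref{thm:undecidable} shows that for general manifolds neither these nor any other computable obstructions are complete.

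The use of Whitehead products to encode Diophantine equations is due to \v{C}adek, Kr\v{c}\'al, Matou\v{s}ek, Vok\v{r}\'inek and Wagner \cite{CKMVW14}. Manin and Weinberger \cite{MW} combined Hilbert's tenth problem with the Smale--Hirsch h-principle to prove undecidability results for immersions. These arguments work over $\Z$ and rely on rational homotopy theory. They do not apply to $F_1\simeq S^1\vee S\R P^\infty$, whose higher homotopy groups are torsion.

Our mechanism is the following. Consider a two-dimensional cycle in $L$ which lifts to the Maslov cover. Each pleat on it has an integer Maslov index, so counting pleats modulo two gives a Laurent polynomial $u\in\F_2[t^{\pm1}]$. The value $u(1)$ is a characteristic number, but $u$ itself depends on how the caustics have been simplified. Pleats of different index cannot meet, and this forces sesquilinear equations on the polynomials of different cycles. We show that every system of such equations can be made to occur. Their solvability is undecidable by Videla's theorem \cite{Vi94} on Hilbert's tenth problem over $\F_2(t)$, the characteristic two case of a theorem of Pheidas \cite{Ph91}.

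\subsection{Applications}

\subsubsection{Generating functions and nearby Lagrangians}

Fronts with only cusps are the ones to which parametrized Morse theory applies most directly. For instance, the theorem of \cite{AD22} is used in \cite{AIS26} to compute the tube torsion of nearby Lagrangian homotopy spheres. Theorem \ref{thm:folds} provides such fronts with no assumption on the topology.

\begin{corollary}\label{cor:gf}
Let $L\subset T^*B$ be a closed connected Lagrangian. If $L$ admits a generating function, then its caustics can be simplified to folds. If $B$ is closed and $L$ is exact, the converse also holds.
\end{corollary}

\subsubsection{Invisible caustics}

Tangencies of corank greater than $k$ occur in codimension at least $(k+1)(k+2)/2$, so their characteristic classes have at least that degree.

\begin{corollary}\label{cor:invisible}
Let $k\geq1$ and $n\geq 2k(k+3)$.
\begin{enumerate}
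\item There is a closed embedded Lagrangian $L\subset\C^n$ whose caustics cannot be simplified to corank at most $k$, although $g_L^*$ vanishes on cohomology with any constant coefficients in all degrees at least $(k+1)(k+2)/2$.
\item Given any algorithmically enumerable family of computable obstructions to simplification to corank at most $k$, there is a closed immersed Lagrangian in $\C^n$ for which they all vanish and the simplification is impossible.
\end{enumerate}
\end{corollary}

\subsection{Structure of the article}

In Section \ref{sec:formal} we show that the formal problem depends only on the stable Gauss map, and we settle the cases of folds and pleats. In Section \ref{sec:hp} we prove the h-principle in higher corank. In Section \ref{sec:compute} we construct the invariants graded by the Maslov index. In Section \ref{sec:hilbert} we prove Theorem \ref{thm:undecidable}. Section \ref{sec:app} contains the decidable cases and the applications.

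\section{Formal caustics}\label{sec:formal}

\subsection{The corank stratification}

\subsubsection{Linear algebra}

For a Euclidean space $E$, let $\Lambda(E)$ be the Grassmannian of Lagrangian planes in $E\oplus iE$. The \emph{kernel} of a plane $P$ is $P\cap E$, and its \emph{corank} is the dimension of the kernel. The planes of corank zero form an affine space. It contains the \emph{vertical} plane $iE$, which is our basepoint. We put $\Lambda_N=\Lambda(\R^N)$ and stabilize by $P\mapsto P\oplus i\R$.

Given a subspace $K\subset E$, the planes transverse to $iK\oplus K^\perp$ are the graphs of the quadratic forms $Q$ on $K\oplus iK^\perp$. In this chart
\begin{equation}\label{eq:chart}
\operatorname{corank}P=\dim\ker(Q|_K).
\end{equation}
Every plane with kernel $K$ lies in this chart. Hence the planes of corank $j$ form a submanifold $\Sigma^j$ of codimension $j(j+1)/2$, with normal bundle $S^2K^*$. The kernel map $\Sigma^j\to\Gr_j(E)$ is a bundle with contractible fibres, so $\Sigma^j$ is connected.

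\subsubsection{Distributions}

Identify $iTL$ with $T^*L$ by a metric. A \emph{distribution} on $L$ is a section of the bundle $\Lambda(TL)$. It is \emph{generic} if it is transverse to every $\Sigma^j$. Suppose that $\gamma$ is transverse to $\Sigma^k$, and let $W=\gamma^{-1}(\Sigma^k)$ have kernel bundle $K$. The derivative of $Q|_K$ is an isomorphism from the normal bundle of $W$ to $S^2K^*$, which we call the \emph{normal derivative} of $\gamma$.

Fix a compatible almost complex structure on $M$. A Lagrangian embedding $f:L\to M$ then identifies $f^*TM$ with $TL\oplus T^*L$, and $T\cF$ becomes a distribution $\gamma_f$. Choose a splitting $L\times\R^N=TL\oplus\nu$. The \emph{stable Gauss map} of a distribution $\gamma$ is $\gamma\oplus i\nu:L\to\Lambda$, and $g_L$ is the stable Gauss map of $\gamma_f$. Its homotopy class is invariant under Hamiltonian isotopy.

A \emph{gauge transformation} is a bundle automorphism of $TL\oplus T^*L$ which preserves $TL$ and multiplies the symplectic form by a positive function. Gauge transformations preserve corank. Those which are the identity on $TL$ are called \emph{shears}. Shears form a convex set, and a change of almost complex structure changes $\gamma_f$ by a shear.

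We will use the following form of the homotopy extension property.
\begin{itemize}
\item[$(*)$] If two homotopies of distributions agree over a compact polyhedron $Z\subset L$, and their initial distributions are homotopic relative to $Z$, then so are their final distributions.
\end{itemize}

\subsection{Destabilization}

\begin{lemma}\label{lem:reduction}
Let $\dim E=n$ and let $\nu$ be another Euclidean space. The set $\mathcal U=\{P\in\Lambda(E\oplus\nu):P\cap\nu=0\}$ deformation retracts onto $\Lambda(E)$, naturally in $E$ and $\nu$ and preserving corank. Its complement is a union of submanifolds of codimension at least $n+1$.
\end{lemma}

\begin{proof}
The planes with $\dim(P\cap\nu)=j$ have codimension $jn+j(j+1)/2$. For the retraction, multiply $\nu$ by $s$ and $i\nu$ by $1/s$. This preserves $E\oplus\nu$, and hence corank. As $s\to0$, a plane $P\in\mathcal U$ converges to $\rho(P)\oplus i\nu$, where $\rho(P)=(P\cap\nu^\omega)/\nu$ is its symplectic reduction. The projection $P\cap(E\oplus\nu)\to\rho(P)\cap E$ is an isomorphism, so corank is also preserved in the limit.
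\end{proof}

We recall that every element of $\ker(\pi_n\Lambda_n\to\pi_n\Lambda)$ is represented by a distribution on the disk which is vertical near the boundary and has only fold tangencies \cite[Theorem 2.11]{AD22}.

\begin{lemma}\label{lem:destab}
Let $\gamma$ and $\gamma'$ be distributions with homotopic stable Gauss maps, and suppose that $\gamma'$ is vertical on a disk $D\subset L$. Then $\gamma$ is homotopic to a distribution which equals $\gamma'$ outside $D$ and has only folds in $D$.
\end{lemma}

\begin{proof}
Choose a homotopy from $\gamma\oplus i\nu$ to $\gamma'\oplus i\nu$. The manifold $L_0=L\setminus\Int D$ deformation retracts onto a polyhedron $Z$ of dimension $n-1$. By general position the homotopy maps $Z\times[0,1]$ into $\mathcal U$. By Lemma \ref{lem:reduction} we may therefore deform it, keeping its ends fixed, so that over $L_0$ it is a homotopy of sections of $\Lambda(TL)$.

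Extend this homotopy over $L_0$ to a homotopy of distributions on $L$, from $\gamma$ to some $\gamma''$. Then $\gamma''=\gamma'$ on $L_0$, and the two are stably homotopic relative to $L_0$. Thus $\gamma''|_D$ lies in $\ker(\pi_n\Lambda_n\to\pi_n\Lambda)$, and the result just recalled applies.
\end{proof}

\begin{proposition}\label{prop:formal}
Let $k\geq1$. A distribution is homotopic to one of corank at most $k$ if and only if its stable Gauss map factors up to homotopy through $F_k$.
\end{proposition}

\begin{proof}
Necessity is clear. Conversely, choose a representative of the stable Gauss map with values in $F_k$. By general position it takes values in $\mathcal U$. Its reduction $\gamma'$ has corank at most $k$ and the same stable Gauss map. Perturb $\gamma'$ to be generic, make it vertical on a disk where it has corank zero, and apply Lemma \ref{lem:destab}.
\end{proof}

\subsection{Folds and pleats}

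Let $\gamma$ be generic of corank at most one. Its tangency locus is a closed hypersurface $\Sigma$, co-oriented by the normal derivative, and its kernel is a line field $K\subset TL|_\Sigma$. A point of $\Sigma$ is a \emph{fold} if $K$ is transverse to $\Sigma$. It is a \emph{pleat} if it lies on the locus $\Sigma'=\{K\subset T\Sigma\}$, this locus is cut out transversely there, and $K$ is transverse to $\Sigma'$ inside $\Sigma$. We use the following case of the h-principle with prescribed chain of singularities.

\begin{theorem}[\cite{AG18b}]\label{thm:AG}
If $\gamma_f$ is homotopic to a distribution with only folds (respectively, only folds and pleats), then the caustics of $L$ can be simplified to folds (respectively, to folds and pleats).
\end{theorem}

Conversely, suppose given a co-oriented closed hypersurface $\Sigma$ and a line field $K\subset TL|_\Sigma$. Define a distribution which is $e^{i\pi s/2}K\oplus iK^\perp$ on a collar $\Sigma\times[-1,1]$ with coordinate $s$, and is vertical elsewhere. Embeddings of a line bundle in $\R^\infty$ are unique up to homotopy. So the stable Gauss map $g(\Sigma,K)$ of this distribution depends only on $\Sigma$ and on the isomorphism class of $K$.

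The fibres of $\Sigma^1\to\R P^\infty$ and the stratum $\Sigma^0$ are contractible. Hence a map $L\to F_1$ transverse to $\Sigma^1$ is homotopic to $g(\Sigma,K)$, where $\Sigma$ and $K$ are its tangency locus and kernel bundle. In the same way, the classes $g(\Sigma,\R)$ with trivial line bundle are exactly those which factor through $\Lambda_1$.

\begin{proof}[Proof of the criterion in Theorem \ref{thm:folds}]
If $L$ has only folds, then $K$ is the normal bundle of the co-oriented hypersurface $\Sigma$. It is therefore trivial, and $g_L\simeq g(\Sigma,\R)$. Conversely, suppose that $g_L\simeq g(\Sigma,\R)$. Taking $K$ to be the normal line of $\Sigma$ gives a distribution with only folds and with stable Gauss map $g_L$. Now apply Lemma \ref{lem:destab} and Theorem \ref{thm:AG}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:criterion} for $k=1$]
It suffices to show that if $g_L\simeq g(\Sigma,K)$, then the caustics can be simplified to folds and pleats. Choose a section $\ell$ of $K$ transverse to zero, and let $v$ be the unit normal to $\Sigma$. Consider the bundle map
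\[ K\to TL|_\Sigma=\R v\oplus T\Sigma,\qquad x\mapsto\langle\ell,x\rangle v+(\nabla\ell)^Tx. \]
It is injective. Its image is transverse to $\Sigma$ away from $\Sigma'=\{\ell=0\}$, and along $\Sigma'$ it is the normal line of $\Sigma'$ in $\Sigma$. So the corresponding distribution has only folds and pleats. Again we conclude by Lemma \ref{lem:destab} and Theorem \ref{thm:AG}.
\end{proof}

\section{The h-principle in higher corank}\label{sec:hp}

Together with Proposition \ref{prop:formal}, the following result completes the proof of Theorem \ref{thm:criterion}.

\begin{theorem}\label{thm:hp}
Let $k\geq2$. If $\gamma_f$ is homotopic to a distribution of corank at most $k$, then the caustics of $L$ can be simplified to corank at most $k$.
\end{theorem}

Wrinkling realizes a formal solution at the cost of raising the corank by one. We avoid this loss by first realizing the stratum of corank $k$ with an explicit model.

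\subsection{Two approximation lemmas}

A \emph{tangential rotation} of $f$ is a homotopy $G_s$ of Lagrangian plane fields in $f^*TM$ with $G_0=df(TL)$. A homotopy of distributions $\gamma_s$ with $\gamma_0=\gamma_f$ gives one as follows. Choose symplectic automorphisms $u_s$ of $f^*TM$ with $u_0=\mathrm{id}$ and $u_s\gamma_s=\gamma_0$, equal to the identity near any closed set near which $\gamma_s$ is constant. Put $G_s=u_s(df(TL))$. Then $\dim(G_s\cap T\cF)$ is the corank of $\gamma_s$.

\begin{theorem}[\cite{AG18a,AG18b}]\label{thm:approx}
Let $G_s$ be a tangential rotation of $f$.
\begin{itemize}
\item[(a)] Let $W\subset L$ be a polyhedron of positive codimension. There is a $C^0$-small Hamiltonian isotopy $\varphi_s$ such that the tangent planes of $\varphi_s\circ f$ are arbitrarily close to $G_s$ near $W$.
\item[(b)] Suppose that $G_s$ is constant near a closed set $A$. There is an exact homotopy $f_s$ of wrinkled Lagrangian embeddings, with $f_0=f$ and fixed near $A$, whose Gauss maps are arbitrarily $C^0$-close to $G_s$. It can be regularized to an exact isotopy of smooth Lagrangian embeddings, starting at $f$, fixed near $A$ and arbitrarily $C^1$-close to $f_s$.
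\end{itemize}
\end{theorem}

Part (a) is in \cite[\S1.4]{AG18a}. Part (b) is the wrinkled approximation theorem of \cite{AG18b} and the regularization procedure given there. All we need to know about a wrinkled Lagrangian embedding is that it is a smooth map whose differential has rank at least $n-1$, with image contained in the plane given by its Gauss map.

\begin{lemma}\label{lem:transverse}
Let $W\subset L$ be a closed submanifold of positive codimension. Let $\beta$ be a distribution homotopic to $\gamma_f$, of corank zero along $W$. After a Hamiltonian isotopy of $f$, the distributions $\gamma_f$ and $\beta$ are homotopic through distributions of corank zero along $W$.
\end{lemma}

\begin{proof}
Let $\gamma_s$ be a homotopy from $\gamma_f$ to $\beta$, and let $f_s=\varphi_s\circ f$ be given by Theorem \ref{thm:approx}(a). Since $f_s$ is close to $f$, we may identify $f_s^*TM$ with $f^*TM$, respecting $\omega$ and $T\cF$. After a small change of $u_s$ and $\gamma_s$ we have $df_s(TL)=G_s$ along $W$. There the two identifications of $TL\oplus T^*L$ with $f^*TM$, given by $df_s$ and by $u_s\circ df$, differ by a gauge transformation $b_s$ with $b_0=\mathrm{id}$. Thus $b_s\gamma_{f_s}=\gamma_s$ along $W$.

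Extend the path $b_s$ over $L$. By $(*)$, the distributions $b_1\gamma_{f_1}$ and $\gamma_1$ are homotopic relative to $W$. Finally, $b_s\gamma_{f_1}$ joins $\gamma_{f_1}$ to $b_1\gamma_{f_1}$ without changing coranks.
\end{proof}

\begin{lemma}\label{lem:lossone}
Let $A\subset L$ be a compact domain, possibly empty, on which $f$ has corank at most $k$. Suppose that $\gamma_f$ is homotopic, relative to a neighborhood of $A$, to a distribution of corank at most $k-1$ on $L\setminus\Int A$. Then the caustics of $L$ can be simplified to corank at most $k$.
\end{lemma}

\begin{proof}
Apply Theorem \ref{thm:approx}(b). On $L\setminus\Int A$ the Gauss map of the wrinkled embedding $f_1$ meets $T\cF$ in dimension at most $k-1$. Since $df_1$ has kernel of dimension at most one, the composition $TL\to TM\to TM/T\cF$ has kernel of dimension at most $k$ there. This condition is open in the $C^1$ topology, so it holds for the regularization. On $A$ nothing has changed.
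\end{proof}

\subsection{A model for the deepest stratum}

\subsubsection{Formal uniqueness}

\begin{lemma}\label{lem:normalform}
Let $k\geq2$ and let $\gamma$ be a generic distribution of corank at most $k$, with corank $k$ locus $W$. Let $\gamma'$ be a distribution defined near $W$, of corank $k$ along $W$. Suppose that some isomorphism of the kernel bundles identifies the normal derivatives of $\gamma$ and $\gamma'$. Then $\gamma$ is homotopic to a distribution which equals $\gamma'$ near $W$ and has corank at most $k-1$ away from $W$.
\end{lemma}

\begin{proof}
The space of injections $\R^k\to\R^n$ is $(n-k-1)$-connected. Since $k\geq2$, we have $\dim W=n-k(k+1)/2\leq n-k-1$. So the two embeddings of the kernel bundle $K$ in $TL|_W$ are homotopic. After applying a path of gauge transformations to $\gamma$, we may assume that they are equal. The normal derivatives still agree.

Extend $K$ to a subbundle of $TL$ near $W$, and write $\gamma$ and $\gamma'$ as graphs of forms $Q$ and $Q'$ as in \eqref{eq:chart}. Both $Q|_K$ and $Q'|_K$ vanish along $W$, with the same invertible normal derivative. So in a small neighborhood of $W$, every convex combination of them vanishes only on $W$. Deform $Q$ linearly to $Q+\chi\cdot(Q'-Q)$, where $\chi$ is a cutoff function supported in this neighborhood and equal to one near $W$.
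\end{proof}

\subsubsection{The generating family}

\begin{lemma}\label{lem:model}
Let $K\to W$ be a Euclidean bundle of rank $k$ over a closed manifold, and let $B$ be the total space of $S^2K^*$. There are a closed disk bundle $D\subset B$ and an isotopy of exact Lagrangian embeddings $\psi_s:D\to T^*B$ with the following properties.
\begin{enumerate}
\item The map $\psi_0$ is the inclusion into the zero section.
\item With respect to the cotangent fibres, $\gamma_{\psi_1}$ has corank at most $k$ and is transverse to $\Sigma^k$. Its corank $k$ locus is $W$, and its kernel bundle is isomorphic to $K$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write points of $B$ as $(w,A)$, with $A$ a symmetric endomorphism of $K_w$. Choose a section $\ell$ of $K$ transverse to zero, and consider the generating family
\[ S(x;w,A)=\tfrac14|x|^4+\tfrac12\langle Ax,x\rangle+\langle\ell(w),x\rangle,\qquad x\in K_w. \]
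Its fibrewise Hessian is $H=A+|x|^2I+2xx^T$. In the coordinates $(w,H,x)$ its fibrewise critical locus is
\[ C=\{Hx-2|x|^2x+\ell(w)=0\}. \]
This equation is regular. Where $x\neq0$ we can vary $H$, and where $x=0$ we have $\ell(w)=0$ and can vary $w$. So $S$ defines an exact Lagrangian immersion $C\to T^*B$, whose kernel at each point is $\ker H$.

This immersion is injective. Indeed, two points with the same image have the same $(w,A)$ and the same $\p_AS=\frac12xx^T$. If they are distinct, they have the form $\pm x$ with $x\neq0$. Adding the two critical point equations gives $\ell(w)=0$. The two values of $\p_wS$ then differ by $2\langle\nabla\ell,x\rangle$, which is nonzero by transversality.

For $a\in[0,1]$ put
\[ W_a=C\cap\{H=-aI\}=\{(w,x):(a+2|x|^2)x=\ell(w)\}. \]
The last equation is regular in $(w,x)$. We can vary $x$ unless $a=0$ and $x=0$, and in that case we can vary $w$. It follows that $H+aI$ vanishes transversely on $C$, and that the closed manifolds $W_a$ form a smooth isotopy in $C$.

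The manifold $W_0$ is the corank $k$ locus of $C$. The normal derivative along it is, up to sign, the derivative of $H$, so the required transversality holds. At the other end, $W_1$ projects diffeomorphically onto $W$, and $H$ is invertible along it. Hence $W_1$ projects to a section $\sigma$ of $B\to W$. Moreover, a neighborhood of $W_1$ in $C$ is the graph of an exact form $dh$ over $\sigma+D$, for a small disk bundle $D$.

Define $\psi_s$ in three stages. First translate $D$ to $\sigma+D$ inside the zero section. Next deform it linearly to the graph of $dh$. Finally slide it inside $C$ by an ambient isotopy which carries $W_1$ to $W_0$ through the $W_a$. The kernel bundle of $\psi_1$ is the pullback of $K$ under a map $W\to W$ homotopic to the identity.
\end{proof}

\subsection{Conclusion of the proof}

\begin{proof}[Proof of Theorem \ref{thm:hp}]
Let $\gamma$ be a generic distribution of corank at most $k$ homotopic to $\gamma_f$. Let $W$ be its corank $k$ locus, with kernel bundle $K$. If $W$ is empty, Lemma \ref{lem:lossone} applies. Otherwise, take the model $\psi_s:D\to T^*B$ of Lemma \ref{lem:model}. Identify $B$ with a tubular neighborhood of $W$ in such a way that $\gamma$ and $\gamma_{\psi_1}$ have the same normal derivative. By Lemma \ref{lem:normalform}, after shrinking $D$ we may assume that $\gamma=\gamma_{\psi_1}$ on $D$ and that $\gamma$ has corank at most $k-1$ away from $W$.

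Extend the homotopy $\gamma_{\psi_s}$ to a homotopy $\beta_s$ of distributions on $L$ with $\beta_1=\gamma$. Then $\beta_0$ has corank zero on $D$. By Lemma \ref{lem:transverse} we may assume that $\gamma_f$ and $\beta_0$ are homotopic through distributions of corank zero along $W$. In particular $f$ is transverse to $\cF$ near $W$.

Choose a compact disk bundle $B_0\subset B$ whose interior contains the projections of all the $\psi_s(D)$. Precompose $f$ with an isotopy of $L$ which fixes $W$ and shrinks $B_0$ towards it. This preserves the previous assumption and makes $f$ transverse to $\cF$ on all of $B_0$. By Weinstein's theorem \cite{We71}, a neighborhood of the zero section in $T^*B_0$ embeds symplectically in $M$, extending $f$ and taking fibres to leaves.

Multiply $\psi_s$ in the fibre direction by a small constant, so that the whole isotopy lies in this neighborhood. We obtain an exact Lagrangian isotopy of the compact piece $f|_D$. Extend it to a Hamiltonian isotopy $\varphi_s$ of $M$, and put $f_s=\varphi_s\circ f$.

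On $D$ we have $\gamma_{f_s}=b_s\beta_s$ for a family of shears $b_s$, which accounts for the scaling and for the choice of almost complex structure. Extend the $b_s$ to shears over $L$. The initial distributions $\gamma_f$ and $b_0\beta_0$ agree on $D$. They are homotopic through distributions of corank zero along $W$, hence of corank zero on a smaller disk bundle $D'$. The space of distributions of corank zero over $D'$ is contractible, so they are homotopic relative to $D'$.

By $(*)$, the distribution $\gamma_{f_1}$ is homotopic relative to $D'$ to $b_1\gamma$. The latter has corank at most $k$ everywhere and at most $k-1$ away from $W$. We conclude by applying Lemma \ref{lem:lossone} to $f_1$, with $A$ a disk bundle in the interior of $D'$.
\end{proof}

\section{Homotopical computation}\label{sec:compute}

For the rest of the article we fix $k\geq1$ and put
\[ d=\tfrac12(k+1)(k+2),\qquad m=d-1=\tfrac12k(k+3),\qquad R=\F_2[t^{\pm1}]. \]
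Note that $m\geq2$. We write $u\mapsto\bar u$ for the involution of $R$ given by $t\mapsto t^{-1}$. All transversality arguments take place in some $\Lambda_N$ with $N$ large.

\subsection{The Maslov index}

Represent the plane $u\R^N$, where $u\in U_N$, by the symmetric unitary matrix $Z=uu^T$. Its corank is the multiplicity of the eigenvalue $1$, and the basepoint is $Z=-I$. The universal cover $\widetilde\Lambda$ consists of the pairs $(Z,\phi)$ with $\det(-Z)=e^{i\phi}$. If the eigenvalues of $Z$ are $e^{i\theta_a}$ with $\theta_a\in[0,2\pi)$, we define the \emph{index} of $(Z,\phi)$ to be the integer
\[ \frac1{2\pi}\Big(\phi-\sum_a(\theta_a-\pi)\Big). \]
The index is unchanged by stabilization and is locally constant on each stratum of constant corank. The generator $t$ of the deck group raises it by one.

The complement of $F_k$ has codimension $d\geq3$. So the pair $(\Lambda,F_k)$ is $m$-connected and $\pi_1F_k=\pi_1\Lambda=\Z$. Consider the $\Z[t^{\pm1}]$-module
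\[ \Pi=\pi_d(\Lambda,F_k). \]
Lift a generic disk representing $w\in\Pi$ to $\widetilde\Lambda$, and count its points of corank $k+1$ modulo two, giving weight $t^j$ to a point of index $j$. This defines a $\Z[t^{\pm1}]$-linear map $c:\Pi\to R$.

\begin{lemma}\label{lem:Pi}
The map $c$ induces an isomorphism $\Pi/2\Pi\simeq R$.
\end{lemma}

\begin{proof}
By the relative Hurewicz theorem and the Thom isomorphism, $\Pi$ is generated by the normal disks to the components of the preimage of $\Sigma^{k+1}$ in $\widetilde\Lambda$. Since $\Sigma^{k+1}$ is connected, one normal disk $\delta$ generates $\Pi$ as a module. We choose it centered at index zero, so that $c(\delta)=1$. A cyclic $R$-module which surjects onto $R$ does so isomorphically.
\end{proof}

\subsection{Counting and linking}

Let $e_1$ be the first basis vector and put
\[ Y=\{P\in\Sigma^k:\ \text{the kernel of $P$ is orthogonal to $e_1$}\}. \]
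This is a submanifold of codimension $k(k+1)/2+k=m$, and it is closed in $F_k$. For $k=1$ it plays the role of the pleat locus. Its preimage in the universal cover of $F_k$ is the union of disjoint closed submanifolds $Y_j$, $j\in\Z$, labelled by the index.

Given a based map $\phi$ from a sphere to $F_k$, lift it to the universal cover, make it transverse to the $Y_j$, and put $\phi_j=\phi^{-1}(Y_j)$. Define
\begin{align*}
\xi&:\pi_mF_k\to R, & \xi(\phi)&=\sum_j\#\phi_j\cdot t^j,\\
\lambda&:\pi_{2m-1}F_k\to R, & \lambda(\phi)&=\sum_{j\neq j'}\lk(\phi_j,\phi_{j'})\,t^{j-j'}.
\end{align*}
Here $\lk$ is the linking number modulo two of disjoint closed $(m-1)$-manifolds in $S^{2m-1}$, and the second sum is over ordered pairs. A generic homotopy in $F_k$ gives pairwise disjoint cobordisms of the $\phi_j$, so both maps are well defined. They are additive, and
\begin{equation}\label{eq:equivariance}
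\xi(t\phi)=t\,\xi(\phi),\qquad\lambda(t\phi)=\lambda(\phi).
\end{equation}

\begin{lemma}\label{lem:boundary}
Let $\p:\Pi\to\pi_mF_k$ be the boundary map. Then $\xi(\p w)=(1+t^{-1})\,c(w)$.
\end{lemma}

\begin{proof}
By linearity it suffices to treat $\delta$. We may represent it by $A\mapsto e^{iA}\oplus(-I)$, where $A$ ranges over a small ball of symmetric $(k+1)\times(k+1)$ matrices. The index at $A$ is minus the number of negative eigenvalues of $A$. The boundary sphere meets $\Sigma^k$ transversely in the matrices $\pm\varepsilon vv^T$ with $v$ a unit vector. These form two copies of $\R P^k$, of indices $0$ and $-1$. The kernel of such a matrix is $v^\perp$, and the projection of $e_1$ to $v^\perp$ has a single nondegenerate zero on $\R P^k$. So the sphere meets each of $Y_0$ and $Y_{-1}$ transversely in one point, and meets no other $Y_j$.
\end{proof}

\begin{lemma}\label{lem:whitehead}
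For $\phi,\psi\in\pi_mF_k$, the Whitehead product satisfies
\[ \lambda([\phi,\psi])=\xi(\phi)\overline{\xi(\psi)}+\overline{\xi(\phi)}\xi(\psi). \]
\end{lemma}

\begin{proof}
Write $S^{2m-1}=\p(D^m\times D^m)$. The preimage of $Y_j$ under $[\phi,\psi]$ consists of the spheres $\{p\}\times S^{m-1}$ with $p\in\phi_j$ and the spheres $S^{m-1}\times\{q\}$ with $q\in\psi_j$. Two spheres of the same kind bound disjoint disks in $D^m\times D^m$. Two spheres of different kinds bound disks which meet once. So for $j\neq j'$ the linking number is $\#\phi_j\#\psi_{j'}+\#\psi_j\#\phi_{j'}$. The same expression vanishes modulo two for $j=j'$, and summing over all $j,j'$ gives the formula.
\end{proof}

\section{Reduction from Hilbert's tenth problem}\label{sec:hilbert}

\subsection{Sesquilinear equations}

\begin{definition}
A \emph{sesquilinear system} is a finite set of equations
\[ z_\alpha(u):=\sum_{i,j=0}^ra_{\alpha ij}\,u_i\bar u_j=0,\qquad a_{\alpha ij}\in R. \]
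It is \emph{solvable} if it has a solution $u_0,\dots,u_r\in R$ with $u_0(1)=1$.
\end{definition}

\begin{proposition}\label{prop:sesqui}
No algorithm decides whether a sesquilinear system is solvable.
\end{proposition}

\begin{proof}
By \cite{Vi94}, no algorithm decides whether a system of polynomial equations with coefficients in $\F_2[t]$ has a solution in $\F_2(t)$. Let
\[ \cO=\{u/u_0:u,u_0\in R,\ u_0(1)=1\} \]
be the local ring of $\F_2(t)$ at $t=1$. It is preserved by the involution. We reduce first to equations over $\cO$ and then to sesquilinear systems.

Each unknown in $\F_2(t)$ can be written as $a/b$ with $a,b\in\cO$ and $b\neq0$, after which we clear denominators. So we only need to express the condition $b\neq0$ by equations. We use a standard device, compare \cite{MB07}. Let $\cO'=\cO[\theta]$, where $\theta(\theta+1)=t+1$. This is a subring of the field $\F_2(\theta)$, and it is free over $\cO$ with basis $1,\theta$. Neither $\theta$ nor $\theta+1$ is a unit in $\cO'$, since both have norm $t+1$. We claim that $b\neq0$ if and only if
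\[ bx=(1+\theta y)\big(1+(\theta+1)z\big)\qquad\text{for some }x,y,z\in\cO'. \]
If $b=0$, one of the two factors must vanish, which is impossible. If $b\neq0$, then $b$ is a unit times $(t+1)^e$ for some $e\geq0$, and we can choose $y$ and $z$ so that the factors are $(1+\theta)^e$ and $\theta^e$. Expanding in the basis $1,\theta$ turns this condition into two equations over $\cO$.

Now take a polynomial system over $\cO$ with coefficients in $R$. After adding unknowns, each equation has one of the forms $x_a=\kappa$ with $\kappa\in R$, $x_a+x_b=x_c$, or $x_ax_b=x_c$. Introduce an unknown $u_0$, and two unknowns $u_a,u_a'$ for each $x_a$. Impose $u_a'\bar u_0=u_0\bar u_a$ for every $a$, and replace the three kinds of equation by
\[ (u_a+\kappa u_0)\bar u_0=0,\qquad(u_a+u_b+u_c)\bar u_0=0,\qquad u_a\bar u_b'=u_c\bar u_0. \]
After division by $u_0\bar u_0$, these say that the elements $x_a=u_a/u_0$ of $\cO$ solve the original system and that $u'_a/u_0=\bar x_a$. Conversely, a solution in $\cO$ gives a solution of the sesquilinear system, with $u_0$ a common denominator for all the $x_a$ and $\bar x_a$.
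\end{proof}

\subsection{The lifting problem of a system}

Fix a sesquilinear system. By adding equations we may assume that, whenever $z_\alpha$ is one of the original equations, the system also contains $tz_\alpha$.

\subsubsection{The complex}

Start with
\[ X_0=S^1\vee\bigvee_{i=0}^rS_i^m\vee\bigvee_\alpha\big(S^{2m-1}\vee S^{2m-1}\big). \]
Let $t$, $\iota_i$ and $\kappa_\alpha,\kappa'_\alpha$ be the homotopy classes of these spheres. Choose lifts $\tilde a_{\alpha ij}\in\Z[t^{\pm1}]$ of the coefficients. Form $X_1$ by attaching, for each $\alpha$, a $2m$-cell along
\[ \rho_\alpha=\sum_{i,j}[\tilde a_{\alpha ij}\iota_i,\iota_j]+(t-1)\kappa_\alpha+2\kappa_\alpha'. \]
Let $g:X_1\to S^1=\Lambda_1$ be a retraction which collapses the other spheres of $X_0$.

We need one more piece to enforce the condition $u_0(1)=1$. The Grassmannian $\Lambda_{k+1}$ is a closed manifold of dimension $d=m+1$. Choose a disk $\Delta\subset\Lambda_{k+1}$ and a map $g_0:\Lambda_{k+1}\to\Lambda$ which is homotopic to the inclusion and sends $\Delta$ to the basepoint. Put $\Gamma=\Lambda_{k+1}\setminus\Int\Delta$.

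Glue $\Gamma$ to $X_1$ by identifying $\p\Gamma$ with $S_0^m$, and extend $g$ by $g_0$. Finally, attach a $2$-cell which identifies $t$ with the generator of $\pi_1\Gamma\simeq\Z$ of Maslov index one, and extend $g$ over it. We obtain a finite complex $X$ of dimension $2m$ with $\pi_1X\simeq\Z$, and a map $g:X\to\Lambda$.

\begin{proposition}\label{prop:complex}
The map $g$ factors up to homotopy through $F_k$ if and only if the system is solvable. Moreover, $g^*$ vanishes on cohomology with constant coefficients in degrees at least $d$.
\end{proposition}

Replace the inclusion $F_k\subset\Lambda$ by a fibration $\cE\to\Lambda$, with fibre $\Phi$ over the basepoint. Then $g$ factors through $F_k$ if and only if it lifts to $\cE$. The fibre is $(m-1)$-connected and $\pi_m\Phi=\Pi$. In particular we may assume that lifts preserve basepoints.

Let $\cE_1$ be the restriction of $\cE$ to $\Lambda_1$. Then $\pi_1\cE_1=\Z$ and $\pi_j\cE_1=\pi_j\Phi$ for $j\geq2$. The map $\cE_1\to\cE\simeq F_k$ is an isomorphism on $\pi_1$, and on $\pi_m$ it is the module map $\p:\Pi\to\pi_mF_k$.

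\subsubsection{The normalization}

A lift of $g$ over $\Gamma$ maps $\p\Gamma$ to $\Phi$, and so determines an element $w\in\Pi$.

\begin{lemma}\label{lem:gadget}
As the lift over $\Gamma$ varies, $c(w)$ ranges over exactly the elements $u\in R$ with $u(1)=1$.
\end{lemma}

\begin{proof}
The manifold $\Gamma$ has the homotopy type of a complex of dimension $m$, so a lift exists. A lift gives a homotopy of $g_0|_\Gamma$ into $F_k$. Extending this homotopy over $\Delta$ produces a map of $\Lambda_{k+1}$ whose restriction to $\Delta$ represents $w$. Thus $c(w)(1)$ is the intersection number modulo two of $g_0$ with $\Sigma^{k+1}$. This number is one, because $\Lambda_{k+1}$ meets $\Sigma^{k+1}$ transversely in the single point $\R^{k+1}$.

The element $w\in H^d(\Lambda_{k+1},\Gamma;\Pi)=\Pi$ is the obstruction to extending the lift over $\Delta$, where $\Pi$ is regarded as a local system. By obstruction theory, the lift over $\Gamma$ can be modified by any class in $H^m(\Gamma;\Pi)$, and this changes $w$ by the coboundary of that class. So $w$ can be changed by any element of the kernel of
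\[ \Pi=H^d(\Lambda_{k+1},\Gamma;\Pi)\to H^d(\Lambda_{k+1};\Pi)=\Pi/(t\pm1)\Pi. \]
The last equality is Poincar\'e duality, and the sign depends on the orientability of $\Lambda_{k+1}$. Hence $c(w)$ can be changed by any multiple of $t+1$.
\end{proof}

\subsubsection{Proof of Proposition \ref{prop:complex}}

Suppose first that $g$ has a lift. Its restriction to $X_1$ is a map $\sigma:X_1\to\cE_1$ with $\sigma_*t=t$. Put $w_i=\sigma_*\iota_i\in\Pi$ and $u_i=c(w_i)$. By Lemma \ref{lem:gadget} we have $u_0(1)=1$.

Push the relation $\sigma_*\rho_\alpha=0$ forward to $F_k$ and apply $\lambda$. The last two terms of $\rho_\alpha$ contribute zero, by \eqref{eq:equivariance} and because $R$ has characteristic two. Lemmas \ref{lem:boundary} and \ref{lem:whitehead} then give
\[ (1+t^{-1})(1+t)\big(z_\alpha(u)+\overline{z_\alpha(u)}\big)=0. \]
So $z_\alpha(u)$ is fixed by the involution for every $\alpha$. For each of the original equations, both $z=z_\alpha(u)$ and $tz$ are fixed. This gives $(t+t^{-1})z=0$, hence $z=0$. The system is therefore solvable.

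Conversely, let $u$ be a solution with $u_0(1)=1$. By Lemma \ref{lem:gadget}, choose a lift over $\Gamma$ whose boundary class $w_0$ has $c(w_0)=u_0$. For $i\geq1$ choose $w_i\in\Pi$ with $c(w_i)=u_i$, and lift $g$ over $S_i^m$ by a representative of $w_i$. Choose any based lift over $S^1$.

Let $V$ be the quotient of $\pi_{2m-1}\cE_1$ by the multiples of $t-1$ and of $2$. The Whitehead product induces a biadditive map $\Pi\times\Pi\to V$, which is invariant under the diagonal action of $t$. By Lemma \ref{lem:Pi} it descends to a pairing $\langle\,,\rangle:R\times R\to V$. We have $\langle t^a,t^b\rangle=\langle t^{a-b},1\rangle$, so $\langle x,y\rangle=\langle x\bar y,1\rangle$ for all $x,y\in R$. Therefore the class of $\sum_{i,j}[\tilde a_{\alpha ij}w_i,w_j]$ in $V$ is $\langle z_\alpha(u),1\rangle=0$. In other words, there are $h_\alpha,h'_\alpha\in\pi_{2m-1}\cE_1=\pi_{2m-1}\Phi$ with
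\[ \sum_{i,j}[\tilde a_{\alpha ij}w_i,w_j]+(t-1)h_\alpha+2h'_\alpha=0. \]
Lift $g$ over the spheres $\kappa_\alpha$ and $\kappa_\alpha'$ by $h_\alpha$ and $h'_\alpha$. The left hand side is then the obstruction to extending the lift over the cell attached along $\rho_\alpha$. So the lift extends over $X_1$. It extends over the remaining $2$-cell because $\Phi$ is simply connected.

It remains to compute $g^*$. The restriction $H^m(X_1)\to H^m(S_0^m)$ is onto. By the Mayer--Vietoris sequence, $H^j(X)$ injects into $H^j(X_1)\oplus H^j(\Gamma)$ for $j\geq d$. In these degrees $H^j(\Gamma)=0$, while $g|_{X_1}$ factors through a circle. \qed

\subsection{The Lagrangian of a system}

\begin{proposition}\label{prop:realize}
Let $n\geq4m=2k(k+3)$. There are a closed $n$-manifold $L$ with $\pi_1L\simeq\Z$, maps $i:X\to L$ and $r:L\to X$ with $r\circ i\simeq\mathrm{id}$, and a Lagrangian immersion $L\to\C^n$ with $g_L\simeq g\circ r$.
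\end{proposition}

\begin{proof}
Let $\tau$ be the tautological real vector bundle over $\Lambda_N$. Since $n\geq2\dim X$, every stable vector bundle over $X$ is the stable tangent bundle of a compact $n$-dimensional thickening $T\simeq X$, with one handle for each cell \cite{Wa66}. Choose $T$ with stable tangent bundle $-g^*\tau$, and let $L$ be its double. Let $r$ be the folding map onto $T\simeq X$, and let $i$ be the inclusion of one half. The handles have index at most $n-3$, so $\pi_1L\simeq\pi_1X$. Since $L=\p(T\times[0,1])$, the bundle $TL\oplus(g\circ r)^*\tau$ is stably trivial.

For $N$ large it follows that $(g\circ r)^*\tau\simeq\nu\oplus\R^n$, where $L\times\R^N=TL\oplus\nu$. Complexifying, we get a unitary bundle isomorphism
\[ \Psi:\nu_\C\oplus\C^n\to L\times\C^N=\nu_\C\oplus TL_\C \]
which takes $i\nu\oplus i\R^n$ to $g\circ r$. The Stiefel manifold $U_N/U_n$ is $2n$-connected. So $\Psi$ is homotopic to $\mathrm{id}\oplus\psi$ for some trivialization $\psi:\C^n\to TL_\C$. The distribution $\psi(i\R^n)$ has stable Gauss map $g\circ r$. By the Gromov--Lees theorem \cite{Gr86,Le76}, $\psi^{-1}$ is homotopic to the complexified differential of a Lagrangian immersion.
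\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:undecidable}]
Since $r\circ i\simeq\mathrm{id}$, the map $g_L\simeq g\circ r$ factors through $F_k$ if and only if $g$ does. By Theorem \ref{thm:criterion} and Proposition \ref{prop:complex}, the caustics of $L$ can be simplified to corank at most $k$ if and only if the system is solvable. For $k=1$ the same holds for folds and pleats. In view of Proposition \ref{prop:sesqui}, it only remains to check that $L$ and $g_L$ can be computed from the system.

The pair $(\Gamma,g_0)$ does not depend on the system. The attaching maps $\rho_\alpha$ are sums of Whitehead products of translates of coordinate spheres, and have explicit simplicial representatives as in \cite{CKMVW14}. So we can compute a finite simplicial model of $(X,g)$.

The proof of Proposition \ref{prop:realize} works for any closed $n$-manifold $L$ equipped with maps $i$ and $r$, a homotopy $r\circ i\simeq\mathrm{id}$, and a stable trivialization of $TL\oplus(g\circ r)^*\tau$. We have shown that such data exist with $\pi_1L\simeq\Z$. By the Nash--Tognoli theorem and semialgebraic approximation, we may take $L$ to be a nonsingular real algebraic set and the other data to be semialgebraic, all defined over the real algebraic numbers.

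Any candidate of this form can be checked by Tarski's algorithm. The condition $\pi_1L\simeq\Z$ can be certified by a finite sequence of Tietze transformations. So an exhaustive search finds the required data. Semialgebraic triangulation and simplicial approximation are effective (compare \cite[\S2]{MW}), and they produce the input described in Remark \ref{rem:intro}.
\end{proof}

Every system is also realized by an embedded Lagrangian, if we give up the control on $\pi_1$. We make no claim of effectivity for this last step.

\begin{proposition}\label{prop:embedded}
Let $n\geq2k(k+3)$. For every sesquilinear system there is a closed embedded Lagrangian $L'\subset\C^n$ whose caustics can be simplified to corank at most $k$ if and only if the system is solvable. Moreover, $g_{L'}^*$ vanishes in degrees at least $d$.
\end{proposition}

\begin{proof}
Perturb the immersion of Proposition \ref{prop:realize} to have transverse double points, and remove them by Lagrangian surgery \cite{Po91}. Call the result $L'$. The trace of the surgery is an immersed Lagrangian cobordism \cite{BC13}, homotopy equivalent to the wedge of $L$ with some circles. The stable Gauss map extends over it. Hence $g_{L'}$ factors through a map $X\vee\bigvee S^1\to\Lambda$ which restricts to $g$ on $X$. This gives the vanishing of $g^*_{L'}$. It also shows that $g_{L'}$ factors through $F_k$ whenever $g$ does.

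Conversely, since $\dim X<n$, the map $i$ can be pushed off the disks of $L$ which are removed by the surgery. So $g$ factors through $g_{L'}$. Now apply Theorem \ref{thm:criterion} and Proposition \ref{prop:complex}.
\end{proof}

\section{Applications}\label{sec:app}

\subsection{The decidable cases}

We use two algorithms. The first decides whether two simplicial maps from a finite complex to a finite simply connected complex are homotopic \cite{FV20}. The second computes the finite set of homotopy classes of such maps when the target has finite homotopy groups \cite{B57}.

\begin{proof}[End of the proof of Theorem \ref{thm:folds}]
Direct sum makes $[L,\Lambda]$ an abelian group. Let $\mu:L\to\Lambda_1$ be the composition of $g_L$ with the retraction $Z\mapsto-\det(-Z)$. Then $g_L$ factors through $\Lambda_1$ if and only if $g_L-\mu=0$. This difference is represented by the composition of $g_L$ with
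\[ Z\mapsto Z\oplus\big(-\det(-Z)^{-1}\big). \]
It takes values in the simply connected manifold $\{\det(-Z)=1\}\simeq SU_N/SO_N$. For $N\geq n+2$ it is null-homotopic in $\Lambda$ if and only if it is null-homotopic in this manifold, which the first algorithm decides.
\end{proof}

\begin{proposition}\label{prop:maslovzero}
For Lagrangians with zero Maslov class, there is an algorithm which decides whether the caustics can be simplified to folds and pleats.
\end{proposition}

\begin{proof}
To a line $K\subset\R^\infty$ associate the loop in $F_1$ which rotates $iK$ by $\pi$ and then rotates $i\R e_1$ by $-\pi$. For $K=\R e_1$ this loop is null-homotopic, so we obtain a map $h:S\R P^\infty\to F_1$ on the reduced suspension.

Suppose that $g_L\simeq g(\Sigma,K)$ has zero Maslov class. Then $g(\Sigma,\R)=0$, and so $g_L=g(\Sigma,K)-g(\Sigma,\R)$. This is the composition of $h$ with the Pontryagin--Thom map of $(\Sigma,K)$. Thus $g_L$ factors through $F_1$ if and only if it factors through $h$.

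For dimension reasons we may replace $S\R P^\infty$ by $S\R P^{2n}$, which is simply connected and has finite homotopy groups. Using the two algorithms, we can list representatives of all the classes in $[L,S\R P^{2n}]$. We then compare their compositions with $h$ to $g_L$ in $SU_N/SO_N$.
\end{proof}

\subsection{Generating functions and nearby Lagrangians}

\begin{proof}[Proof of Corollary \ref{cor:gf}]
By the theorem of Giroux and Latour \cite{Gi90,La91}, see also \cite{ACGK25}, a closed exact Lagrangian in $T^*B$ admits a generating function if and only if $g_L$ is null-homotopic. A Lagrangian with a generating function is exact, so the first claim follows from Theorem \ref{thm:folds}.

If $B$ is closed and $L$ is exact, then the Maslov class of $L$ vanishes by the theorem of Abouzaid and Kragh \cite{K13}. In this case $g_L$ factors through $\Lambda_1$ only if it is null-homotopic, which gives the converse.
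\end{proof}

\subsection{Invisible caustics}

\begin{proof}[Proof of Corollary \ref{cor:invisible}]
For (1), apply Proposition \ref{prop:embedded} to the unsolvable equation $u_0\bar u_0=0$.

For (2), suppose that the family detected every impossible simplification. Given a sesquilinear system, compute its Lagrangian as in the proof of Theorem \ref{thm:undecidable}. Then search in parallel for a solution of the system and for a nonvanishing obstruction. Exactly one of the two searches terminates. This decides solvability, contradicting Proposition \ref{prop:sesqui}.
\end{proof}

\end{document}
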